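\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[margin=1.08in]{geometry}
\allowdisplaybreaks
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{fact}{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cE}{\mathcal{E}_\delta}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\A}{\pmb A}
\newcommand{\X}{\pmb X}
\newcommand{\x}{\pmb x}
\newcommand{\y}{\pmb y}
\newcommand{\z}{\pmb z}
\newcommand{\ba}{\pmb a}
\newcommand{\bg}{\pmb g}
\newcommand{\br}{\pmb r}
\newcommand{\bu}{\pmb u}
\newcommand{\bv}{\pmb v}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

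\begin{document}
\title{Adversarial Phase Retrieval at Finite Oversampling:\\ Exact Phase Transitions for Least Absolute Deviation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exact fraction of adversarial outliers that least absolute deviation corrects in real Gaussian phase retrieval, at every oversampling ratio $\delta=m/n>2$, for both amplitude and intensity measurements. Below the threshold all signals are recovered stably, and above it recovery fails. Sharp values were previously available only in the limit $\delta\to\infty$. The two models differ qualitatively: the amplitude model corrects a positive fraction of outliers for every $\delta>2$, while one outlier defeats the intensity model for $2<\delta\le2.06$. For linear measurements we obtain the exact strong threshold of $\ell_1$ decoding and of basis pursuit, that is, the neighborliness of randomly projected cross-polytopes. All thresholds are given by one Parisi-type variational formula, which we prove for the extreme low-dimensional projections of a Gaussian point cloud. The formula also implies that the attainable empirical laws of these projections form a convex set.
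\end{abstract}

\section{Introduction}
Phase retrieval asks for a signal $\x_0\in\R^n$ given the magnitudes of $m$ linear measurements. In applications some of the recorded values are grossly wrong, and the errors may depend on the signal and on the instrument. Let $\A=[\ba_1,\dots,\ba_m]^\tp\in\R^{m\times n}$ have independent standard Gaussian entries, and write
\[
\cA_0(\x)=\A\x,\qquad \cA_1(\x)=|\A\x|,\qquad \cA_2(\x)=|\A\x|^2
\]
for linear, amplitude and intensity measurements. We observe
\[
\pmb b=\cA_k(\x_0)+\pmb\omega+\z,\qquad \|\z\|_0\le sm,
\]
where $\pmb\omega$ is dense noise and $\z$ is chosen by an adversary who sees everything. The least absolute deviation (LAD) estimator solves
\begin{equation}\label{lad}
\min_{\x\in\R^n}\|\cA_k(\x)-\pmb b\|_1 .
\end{equation}

Huang, Li and Xu \cite{HLX} showed that \eqref{lad} has sharp thresholds $s^{*,1}\approx0.2043$ and $s^{*,2}\approx0.1185$. The linear analogue, $0.239$, is due to Dwork, McSherry and Talwar \cite{DMT}. These numbers describe the limit $m/n\to\infty$, in which every projection of the rows of $\A$ looks Gaussian. The experiments of \cite{HLX} use $m=500n$, whereas phase retrieval is interesting when $m$ is a small multiple of $n$. There the adversary can search for directions along which the rows look far from Gaussian. This leads to the question studied here:
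\begin{quote}
\emph{If $m/n\to\delta<\infty$, what fraction of adversarial outliers does LAD correct?}
\end{quote}
For $k=0$ this is the question of Cand\`es and Tao \cite{CT} on decoding by linear programming. It is equivalent to finding the strong threshold of compressed sensing, for which Donoho \cite{Don} gave a well-known lower bound. To our knowledge, neither the value nor the existence of a sharp threshold has been established for any of the three models.

\subsection{Our Contributions}
We prove that a sharp threshold exists in each model and that it equals
\[
\frac12-\frac12\,\sup_{r}\ \inf_{t>0}\ \cE\Big(\Big|\frac rt-1\Big|\Big).
\]
Here $r$ ranges over an explicit family of functions of at most two variables, and $\cE$ is the functional \eqref{E}, which involves only Gaussian integrals in dimension at most two. The main step is to compute the largest empirical mean of an arbitrary Lipschitz function over all $d$-dimensional projections of $\ba_1,\dots,\ba_m$. We also prove a minimax theorem for several such means. It is needed because the top $s$-fraction of a residual is not an empirical mean.

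The answer is variational, and we do not evaluate it numerically. The results concern global minimizers of \eqref{lad}, and we give no algorithm for the nonconvex cases $k=1,2$.

\subsection{Comparisons to Related Work}
Recovery guarantees for phase retrieval with outliers include \cite{ZCL,DR,HLX2,DB}. They require $m\ge Cn$ for a large constant $C$, or more measurements, and do not locate a transition at a given ratio. In the linear model, the \emph{weak} threshold, where the support and signs of $\z$ are independent of $\A$, is known exactly \cite{Don,ALMT}. The \emph{strong} threshold involves a union of exponentially many cones. It was bounded by face counting in \cite{Don} and by Gaussian comparison inequalities in \cite{Sto}.

The problem behind our formula is the spherical perceptron with vector spins. Its free energy for $d=1$ was predicted by Gy\"orgyi and Reimann \cite{GR}. For general $d$, Montanari and Zhou \cite{MZ} conjectured a formula of the form \eqref{E} from the replica method, and related it to the convex hull of the attainable laws.

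Our upper bound uses the contact-point method of Mourrat \cite{Mou,Mou2}. Our lower bound uses the cavity scheme of Aizenman, Sims and Starr \cite{ASS}. Both rest on Panchenko's ultrametricity and synchronization theorems \cite{Pan,Pan2}. Bounds of these two kinds were combined for other nonconvex models in \cite{CM,CIM}. We understand that the free energy for $d=1$ and bounded potentials, obtained from a similar pair of bounds, was announced in \cite{OAI}. We have not checked that preprint and do not use it, and we claim no priority for that case. Phase retrieval requires $d=2$, zero temperature, unbounded potentials and the minimax theorem. We handle the cavity step by cutting the configuration space with a random hyperplane, which works in the same way for every $d$.

\subsection{Notations and Preliminaries}
Throughout, $n\to\infty$ and $m/n\to\delta\in(1,\infty)$. ``With high probability'' means with probability tending to one. As in \cite{HLX}, we use
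\[
\dist_1(\x,\y)=\min_\pm\|\x\pm\y\|_2,\qquad \dist_2(\x,\y)=\|\x-\y\|_2\|\x+\y\|_2,
\]
and we put $\dist_0(\x,\y)=\|\x-\y\|_2$. For fixed $d$, let $\V_n=\{\X\in\R^{n\times d}:\X^\tp\X=I\}$, with uniform probability measure $d\X$. For $\phi:\R^d\to\R$ put
\[
\widehat\phi(\X)=\frac1m\sum_{i=1}^m\phi(\X^\tp\ba_i).
\]
The letter $G$ denotes a standard Gaussian vector in $\R^d$, and $L$ is a Lipschitz constant of $\phi$. For matrices, $P\cdot Q=\tr(P^\tp Q)$, $\|P\|$ is the operator norm, and $\preceq$ is the semidefinite order. Constants $c,C$ do not depend on $n$. With high probability,
\begin{equation}\label{op}
\|\A\|\le3\sqrt m,\qquad\text{and hence}\qquad \frac1m\sum_i|\X^\tp\ba_i|^2\le9d\quad\text{for all }\X\in\V_n .
\end{equation}

\subsection{Organization}
Section \ref{s:main} states the results. Section \ref{s:frame} reduces recovery to a problem about projections. Section \ref{s:parisi} proves the variational formula, and Section \ref{s:proof} derives the thresholds. Appendix \ref{a:facts} states the cited facts from spin glass theory. Appendices \ref{a:gauss} and \ref{a:spike} contain auxiliary proofs.

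\section{Main Results}\label{s:main}
\subsection{The Variational Formula}
A \emph{scheme} consists of an integer $N\ge0$, numbers $0<\gamma_1<\dots<\gamma_N$, and symmetric $d\times d$ matrices $0\preceq q_0\preceq\dots\preceq q_N=I$ and $\Gamma\succ0$. Given a Lipschitz function $\phi:\R^d\to\R$, set
\[
D_N=\Gamma,\qquad f_N(\xi)=\sup_{w\in\R^d}\Big\{\phi(\xi+w)-\tfrac12w^\tp\Gamma^{-1}w\Big\}.
\]
For $j=N,\dots,1$, set $D_{j-1}=D_j+\gamma_j(q_j-q_{j-1})$ and
\begin{equation}\label{rec}
f_{j-1}(\xi)=\frac1{\gamma_j}\log\E\exp\Big[\gamma_jf_j\big(\xi+(q_j-q_{j-1})^{1/2}G\big)\Big].
\end{equation}
Taking the infimum over all schemes, define
\begin{equation}\label{E}
\cE(\phi)=\inf\Big\{\E f_0(q_0^{1/2}G)+\frac1{2\delta}\Big[q_0\cdot D_0^{-1}+\sum_{j=1}^N\frac1{\gamma_j}\log\frac{\det D_{j-1}}{\det D_j}\Big]\Big\}.
\end{equation}

\begin{theorem}\label{t:E}
Let $d\ge1$ and let $\phi,\phi_1,\dots,\phi_J:\R^d\to\R$ be Lipschitz. Then, in probability,
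\begin{align}
\max_{\X\in\V_n}\widehat\phi(\X)&\longrightarrow\cE(\phi),\label{gs}\\
\max_{\X\in\V_n}\min_{j\le J}\widehat\phi_j(\X)&\longrightarrow\min_{\mu_j\ge0,\ \sum\mu_j=1}\cE\Big(\sum_j\mu_j\phi_j\Big).\label{mm}
\end{align}
\end{theorem}

\begin{remark}
By \eqref{gs}, $\cE$ is monotone, sublinear and commutes with adding constants. Apply \eqref{mm} to functions $\pm(\phi_j-\int\phi_j\,d\nu)$. It shows that a law $\nu$ on $\R^d$ can be approximated weakly by the empirical law of some projection if and only if $\int\phi\,d\nu\le\cE(\phi)$ for all bounded Lipschitz $\phi$. The attainable laws therefore form a convex set.
\end{remark}

\begin{definition}\label{d:sharp}
A number $s^*$ is the \emph{sharp threshold} of model $k$ if there is $C=C(\delta)$ such that, for each fixed $s\in(0,1)$, the following holds with high probability.
\begin{itemize}
\item[(i)] If $s<s^*$, then for all $\x_0$, $\pmb\omega$ and $\z$ with $\|\z\|_0\le sm$, every solution $\x_\star$ of \eqref{lad} satisfies
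\[
\dist_k(\x_\star,\x_0)\le\frac{C}{s^*-s}\cdot\frac{\|\pmb\omega\|_1}{m}.
\]
\item[(ii)] If $s>s^*$, there are $\x_0$ and $\z$ with $\|\z\|_0\le sm$ such that, for $\pmb\omega=\pmb0$, the signal $\x_0$ does not solve \eqref{lad}.
\end{itemize}
\end{definition}

\subsection{Sharp Threshold for Amplitude Measurement}
For $\xi\in\R^2$ write $\xi_\theta=\xi_1\cos\theta+\xi_2\sin\theta$. Define the family of \emph{profiles}
\[
\mathscr R_1=\big\{\xi\mapsto\min(|\xi_1|,R|\xi_\theta|):\ 0\le\theta\le\pi/2,\ 1\le R<\infty\big\}.
\]
\begin{theorem}\label{t:amp}
For every $\delta>2$, the amplitude model has the sharp threshold
\[
s^{*,1}(\delta)=\frac12-\frac12\sup_{r\in\mathscr R_1}\inf_{t>0}\cE\big(|r/t-1|\big),
\]
and $s^{*,1}(\delta)>0$.
\end{theorem}
\begin{remark}
If $m\le2n-2$, the rows split into two sets neither of which spans $\R^n$, so even clean data do not determine every signal up to sign. Thus nothing is possible for $\delta<2$.
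\end{remark}

\subsection{Sharp Threshold for Intensity Measurement}
Let $\mathscr R_2=\{\xi\mapsto|\xi_1\xi_\theta|:0\le\theta\le\pi/2\}$. These profiles grow quadratically. Let $\Pi_K$ be the projection onto the disc of radius $K$, put $r_K=r\circ\Pi_K$, and define
\[
\cE(|r/t-1|)=\lim_{K\to\infty}\cE(|r_K/t-1|).
\]
Lemma \ref{l:spike} shows that the limit exists.
\begin{theorem}\label{t:int}
For every $\delta>2$, the intensity model has the sharp threshold
\[
s^{*,2}(\delta)=\frac12-\frac12\sup_{r\in\mathscr R_2}\inf_{t>0}\cE\big(|r/t-1|\big).
\]
If $2<\delta\le2.06$, then $s^{*,2}(\delta)=0$, and with high probability a single outlier causes failure.
\end{theorem}
\begin{remark}
Combined with \cite{HLX}, these theorems show that $s^{*,1}(\delta)$ and $s^{*,2}(\delta)$ tend to the constants $0.2043\ldots$ and $0.1185\ldots$ as $\delta\to\infty$. Near the injectivity limit the advantage of amplitudes takes a stronger form: one threshold is positive and the other is zero. We have not optimized the constant $2.06$.
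\end{remark}

\subsection{Sharp Threshold for Linear Measurement}
Let $d=1$ and let $\mathscr R_0$ consist of the single profile $r(\xi)=|\xi|$.
\begin{theorem}\label{t:lin}
For every $\delta>1$, the linear model has the sharp threshold
\[
s^{*,0}(\delta)=\frac12-\frac12\inf_{t>0}\cE\big(\big||\xi|/t-1\big|\big).
\]
Moreover, let $\pmb B$ be a $p\times m$ standard Gaussian matrix with $p/m\to1-1/\delta$. If $s<s^{*,0}(\delta)$, then with high probability every $sm$-sparse $\z$ is the unique minimizer of $\|\z'\|_1$ subject to $\pmb B\z'=\pmb B\z$. If $s>s^{*,0}(\delta)$, then with high probability this fails for some $sm$-sparse $\z$.
\end{theorem}
\begin{remark}
The last property says that the image of the cross-polytope under $\pmb B$ is centrally $sm$-neighborly \cite{Don}. Every choice of $t$ and of a scheme gives a lower bound on this threshold, and the supremum of these bounds is exact.
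\end{remark}

\section{A Framework for Adversarial Recovery}\label{s:frame}
\subsection{Residuals and Their Imbalance}
A \emph{residual} is a vector $\br=|\cA_k(\x)-\cA_k(\y)|/\dist_k(\x,\y)$ with $\dist_k(\x,\y)>0$. For $k=1,2$, change the sign of $\y$ if necessary so that $R=\|\x+\y\|_2/\|\x-\y\|_2\ge1$. Let $\bu,\bv$ be the unit vectors along $\x-\y$ and $\x+\y$. Then
\[
r_i=\min(|\ba_i^\tp\bu|,R|\ba_i^\tp\bv|)\quad(k=1),\qquad r_i=|\ba_i^\tp\bu|\,|\ba_i^\tp\bv|\quad(k=2).
\]
Every triple $(\bu,\bv,R)$ occurs. Hence, for $k=0,1,2$, the residuals are exactly the vectors
\[
r(\A\X)=\big(r(\X^\tp\ba_i)\big)_{i\le m},\qquad r\in\mathscr R_k,\quad\X\in\V_n .
\]
For $\br\in\R^m_+$ with mean $\bar r$, define the \emph{imbalance}
\begin{equation}\label{B}
B_s(\br)=\max_{\substack{\vartheta\in[0,1]^m\\ \sum\vartheta_i\le sm}}\frac1m\sum_i(2\vartheta_i-1)r_i=\min_{t\ge0}\Big\{\frac1m\sum_i|r_i-t|-(1-2s)t\Big\}.
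\end{equation}
The second equality is linear programming duality. The minimum is attained at some $t\le\bar r/s$, and the maximum at some $\vartheta$ with at most $\lceil sm\rceil$ nonzero entries. Replacing $\vartheta$ by $(1-\Delta)\vartheta+\Delta\pmb1$ gives
\begin{equation}\label{slope}
B_{s+\Delta}(\br)\ge(1-\Delta)B_s(\br)+\Delta\,\bar r\qquad(0\le\Delta\le1).
\end{equation}
A uniform bound $B_s\le-c$ is the robust outlier bound condition of \cite{HLX}, and the next lemma is their argument.

\begin{lemma}\label{l:rob}
If $B_s(\br)\le-c<0$ for all residuals, then $\dist_k(\x_\star,\x_0)\le2\|\pmb\omega\|_1/(cm)$ whenever $\|\z\|_0\le sm$. If $B_s(\br)>0$ for some residual, then $\lceil sm\rceil$ outliers can cause failure.
\end{lemma}
\begin{proof}
Let $\mathcal S$ be the support of $\z$ and $\pmb e=\cA_k(\x_\star)-\cA_k(\x_0)$. From $\|\pmb e-\z-\pmb\omega\|_1\le\|\z+\pmb\omega\|_1$ we get $\|\pmb e_{\mathcal S^c}\|_1-\|\pmb e_{\mathcal S}\|_1\le2\|\pmb\omega\|_1$. This proves the first claim.

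For the second, there are $\x,\x_0$ and $|\mathcal S|\le\lceil sm\rceil$ such that $\pmb e=\cA_k(\x)-\cA_k(\x_0)$ satisfies $\|\pmb e_{\mathcal S}\|_1>\|\pmb e_{\mathcal S^c}\|_1$. With $\z=\pmb e_{\mathcal S}$, these two norms are the losses of $\x_0$ and $\x$.
\end{proof}

\subsection{Nondegeneracy of Residuals}
\begin{lemma}\label{l:small}
For every $\eta>0$ there is $\kappa>0$ such that, with high probability, every unit vector $\bu$ has $|\ba_i^\tp\bu|\le\kappa$ for at most $n+\eta m$ indices. Consequently, if $k=0$ or $\delta>2$, there is $c_0=c_0(\delta)>0$ such that with high probability $\bar r\ge c_0$ for all residuals.
\end{lemma}
\begin{proof}
Suppose that \eqref{op} holds and the first claim fails. Then some set $\mathcal I$ of size $\lceil n+\eta m\rceil$ and some point $\bu'$ of a fixed $\kappa$-net of the sphere satisfy $\|\A_{\mathcal I}\bu'\|_2\le4\kappa\sqrt m$. This has probability at most $2^m(3/\kappa)^n(C\kappa)^{n+\eta m}$, which tends to zero for small $\kappa$.

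If $\delta>2$ and $\eta$ is small, then for any unit $\bu,\bv$ at least $m-2n-2\eta m\ge cm$ indices have both $|\ba_i^\tp\bu|>\kappa$ and $|\ba_i^\tp\bv|>\kappa$. The case $k=0$ needs only one vector.
\end{proof}

\section{Analysis of the Extreme Projections}\label{s:parisi}
\subsection{The Free Energy}
A \emph{step path} is a function $q$ on $[0,1)$ with $q(u)=q_j$ on $[\zeta_j,\zeta_{j+1})$, where
\[
0=\zeta_0<\zeta_1<\dots<\zeta_{N+1}=1,\qquad0\preceq q_0\preceq\dots\preceq q_N\preceq q_{N+1}:=I .
\]
For a function $f$, start from $f_{N+1}=f$, apply \eqref{rec} with $\gamma_j=\zeta_j$, and put $V_f(q)=\E f_0(q_0^{1/2}G)$. In this section $D_j=\sum_{i=j+1}^{N+1}\zeta_i(q_i-q_{i-1})$. If $q_N\prec I$, define the Crisanti--Sommers entropy
\[
S(q)=\frac12\Big[q_0\cdot D_0^{-1}+\sum_{j=1}^N\frac1{\zeta_j}\log\frac{\det D_{j-1}}{\det D_j}+\log\det D_N\Big].
\]
Adding break points changes neither $V_f$ nor $S$.

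\begin{theorem}\label{t:P}
For Lipschitz $\phi$, in probability,
\[
\frac1n\log\int e^{m\widehat\phi(\X)}d\X\longrightarrow\cP(\phi):=\inf_{q:\,q_N\prec I}\big\{\delta V_\phi(q)+S(q)\big\}.
\]
\end{theorem}

We record three tools. First, for $D\succ0$, $\Delta\succeq0$ and $\zeta\ne0$ with $D+\zeta\Delta\succ0$,
\begin{equation}\label{quad}
\frac1\zeta\log\E e^{-\frac\zeta2|D^{-1/2}(\xi+\Delta^{1/2}G)|^2}=-\frac12\xi^\tp(D+\zeta\Delta)^{-1}\xi-\frac1{2\zeta}\log\frac{\det(D+\zeta\Delta)}{\det D}.
\end{equation}
Put $\psi_\eps(\xi)=-|\xi|^2/(2\eps)$. The matrices $D_j$ of the path $q/(1+\eps)$ are $(D_j+\eps I)/(1+\eps)$. Iterating \eqref{quad} therefore gives, for every step path,
\begin{equation}\label{Spsi}
\log\E e^{\psi_\eps(G)}-V_{\psi_\eps}(q)=S\big(q/(1+\eps)\big).
\end{equation}
The other two tools are proved in Appendix \ref{a:gauss}.

\begin{lemma}\label{l:mono}
If $p,q$ are step paths, $\eps\ge0$ and $\int_u^1(p-q)\succeq-\eps I$ for all $u$, then $V_\phi(p)\le V_\phi(q)+\eps L^2/2$.
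\end{lemma}

\begin{lemma}\label{l:comp}
Let $Y_1,\dots,Y_M$ be independent centered $\R^d$-valued Gaussian fields on a probability space, with a common covariance kernel $Q$ equal to $I$ on the diagonal. Let $U$ be an independent centered scalar Gaussian field with bounded covariance $c$. Replacing $(Q,c)$ by another such pair $(Q',c')$ changes $\E\log\int\exp(\sum_i\phi(Y_i)+U)$ by at most $\frac12ML^2\sup\|Q-Q'\|+\sup|c-c'|$.
\end{lemma}

\subsection{The Enriched Model}
Fix $N\ge1$ and break points $\zeta$, and let $(v_\alpha)$ be the Ruelle cascade of Fact \ref{f:rpc}. A configuration is a pair $(\X,\alpha)$. Two configurations have overlaps
\[
Q_{12}=(\X^1)^\tp\X^2,\qquad\widetilde Q_{12}=\operatorname{diag}\big(Q_{12},(\alpha^1\wedge\alpha^2)/N\big).
\]
The Hamiltonian has three parameters.
\begin{itemize}
\item For $\lambda\in[0,\delta]$, the number $M$ of rows is Poisson with mean $n\lambda$.
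\item For $h=(h_0,\dots,h_N)$ with $0\preceq h_0\preceq\dots\preceq h_N$, let $W(\alpha)\in\R^{n\times d}$ be a centered Gaussian field whose rows are independent with covariance $h_{\alpha\wedge\alpha'}$. We identify $h$ with the step function having break points $\zeta$.
\item The parameter $y\in[0,2]^{\mathbb N}$ weights a perturbation. Enumerate the kernels of Fact \ref{f:sync} in dimension $d+1$ as $C_1,C_2,\dots$, scaled to be bounded by $1$ and $1$-Lipschitz on $\{\|\widetilde Q\|\le1\}$. Let $U_j(\X,\alpha)$ be independent centered Gaussian fields with covariances $C_j(\widetilde Q_{12})$.
\end{itemize}
With $\sigma_n=n^{1/3}$ and all ingredients independent, put
\begin{gather*}
H(\X,\alpha)=\sum_{i\le M}\phi(\X^\tp\ba_i)+\sqrt n\,W(\alpha)\cdot\X-\frac n2\tr h_N+\sigma_n\sum_j2^{-j}y_jU_j(\X,\alpha),\\
Z=\sum_\alpha v_\alpha\int e^{H(\X,\alpha)}d\X,\qquad\Phi_n(\lambda,h,y)=\E\log Z .
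\end{gather*}
Write $\langle\cdot\rangle$ for the Gibbs average over independent replicas. Let $\bg,\bg_1,\bg_2,\dots$ be fresh standard Gaussian vectors in $\R^n$. By Jensen's inequality,
\begin{equation}\label{inc}
\E\phi(G)\le\E\log\langle e^{\phi(\X^\tp\bg)}\rangle\le\log\E e^{\phi(G)},
\end{equation}
so one more row changes the expected logarithm by $O(1)$. Differentiating the Poisson weights and integrating by parts give
\begin{equation}\label{der}
\begin{gathered}
\partial_\lambda\Phi_n=n\,\E\log\langle e^{\phi(\X^\tp\bg)}\rangle,\qquad0\le\partial_{y_j}\Phi_n\le4^{1-j}\sigma_n^2,\\
\frac{d}{d\tau}\Big|_{0+}\Phi_n(\lambda,h+\tau\dot h,y)=-\frac n2\E\langle\dot h_{\alpha^1\wedge\alpha^2}\cdot Q_{12}\rangle,
\end{gathered}
\end{equation}
for any $0\preceq\dot h_0\preceq\dots\preceq\dot h_N$. It follows that, uniformly in $y$,
\begin{equation}\label{depois}
\Phi_n(\delta,0,y)=\E\log\int e^{m\widehat\phi}\,d\X+o(n).
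\end{equation}

Each $C_j$ is a polynomial in $\alpha^1\wedge\alpha^2$ whose coefficients are positive semidefinite kernels in $\X$. Hence $U_j$, like $W$, is a sum of independent fields attached to the vertices on the path from the root to $\alpha$. Fact \ref{f:rpc} thus applies conditionally on $M$, the rows and the root fields. It gives $\E\langle\mathbf1\{\alpha^1\wedge\alpha^2\ge j\}\rangle=1-\zeta_j$, and it shows that $\log Z$ is within $O(1)$ in $L^1$ of its conditional mean. Given $M$, that mean is a function of standard Gaussian variables with squared Lipschitz constant at most $ML^2+n\tr h_0+C\sigma_n^2$. Together with \eqref{inc}, this yields
\begin{equation}\label{conc}
\E|\log Z-\Phi_n|\le C\sqrt n\qquad\text{uniformly for bounded }h.
\end{equation}

The next lemma, also proved in Appendix \ref{a:gauss}, bounds the model without rows.
\begin{lemma}\label{l:init}
For every step path $q$ with break points $\zeta$ and $q_N\prec I$, all large $n$ and all $h$,
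\[
\Phi_n(0,h,0)\le n\Big[S(q)-\frac12\int_0^1h\cdot q\Big]+C_q\sqrt n\,(1+\tr h_N).
\]
\end{lemma}

\subsection{Proof of Theorem \ref{t:P}}
By Gaussian concentration it suffices to prove convergence of the expectation. We use the penalty
\[
\pi_n(y)=16\sigma_n^2\sum_j4^{-j}(y_j-1)^2=O(\sigma_n^2).
\]

\medskip\noindent{\bf Step 1: Structure of the overlaps at a near maximum.}
For a nondecreasing matrix path $p$, write $p^K(u)=p(\lfloor Ku\rfloor/K)$.
\begin{proposition}\label{p:over}
Consider a sequence $(\lambda,h,y)=(\lambda_n,h_n,y_n)$ with $h_n$ bounded, such that $y_n$ maximizes $\Phi_n(\lambda_n,h_n,\cdot)-\pi_n$ up to an error $O(\sqrt n)$. Along a subsequence there is a nondecreasing path $p$ with $0\preceq p\preceq I$ such that:
\begin{itemize}
\item[(a)] $\E\langle Q_{12}\mathbf1\{\alpha^1\wedge\alpha^2\ge j\}\rangle\to\int_{\zeta_j}^1p$ for $0\le j\le N$;
\item[(b)] $\E\log\langle\exp\sum_{i\le J}f(\X^\tp\bg_i)\rangle\to J\lim_{K\to\infty}V_f(p^K)$ for $J\ge1$ and $f\in\{\phi,\psi_\eps\}$.
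\end{itemize}
\end{proposition}
\begin{proof}
Fix $j$. Resetting $y_j$ to $1$ and using \eqref{der} gives $16(y_j-1)^2\le4|y_j-1|+o(1)$, because $\sqrt n=o(\sigma_n^2)$. So $y_j\in[1/2,3/2]$ for large $n$.

Put $\tau=n^{1/4}$. Let $Z^\pm$ and $\Phi^\pm$ correspond to replacing $y_j$ by $y_j\pm2^j\tau/\sigma_n$, which lies in $[0,2]$ for large $n$. Then $Z^\pm/Z=\langle e^{\pm\tau U_j}\rangle$. Near maximality gives
\[
\Phi^++\Phi^--2\Phi_n\le32\tau^2+O(\sqrt n)=O(\sqrt n).
\]
Let $b=(\Phi^+-\Phi^-)/(2\tau)$. Both variables $\log\langle e^{\pm\tau(U_j-b)}\rangle$ have mean $\frac12(\Phi^++\Phi^--2\Phi_n)$, and by \eqref{conc} their fluctuations are $O(\sqrt n)$. Jensen's inequality gives
\[
\tau\,\E\langle|U_j-b|\rangle\le\log2+\E\max_\pm\log\langle e^{\pm\tau(U_j-b)}\rangle=O(\sqrt n).
\]
Thus $\E\langle|U_j-\E\langle U_j\rangle|\rangle=o(\sigma_n)$. For a bounded continuous function $F$ of the overlaps of $K$ replicas, integration by parts gives
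\[
\E\langle F\,U_j(\X^1,\alpha^1)\rangle=\sigma_n2^{-j}y_j\,\E\Big\langle F\Big(\sum_{\ell\le K}C_j(\widetilde Q_{1\ell})-KC_j(\widetilde Q_{1,K+1})\Big)\Big\rangle .
\]
Compare this with the case $F=1$, $K=1$. Since $\widetilde Q_{11}=I$, every subsequential limit of the array $(\widetilde Q_{\ell\ell'})$ satisfies \eqref{gg}.

Fix such a limit. By Fact \ref{f:sync}, $\widetilde Q_{\ell\ell'}=\Psi(T_{\ell\ell'})$ for $\ell\ne\ell'$, where $T=\tr\widetilde Q$ and $\Psi$ is continuous and nondecreasing. Let $\chi$ be the right-continuous quantile function of $T_{12}$, and let $p$ be the upper left $d\times d$ block of $\Psi\circ\chi$. The last diagonal entry of $\Psi(\chi(u))$ is nondecreasing in $u$, and it is at least $j/N$ on a set of measure $1-\zeta_j$. That set is $[\zeta_j,1)$ up to an endpoint, which proves (a).

For (b), we first check that the quantity in question is continuous in the law of the overlap array. Let $F=\sum_{i\le J}f(\X^\tp\bg_i)$, and let $Z_K$ be the average of $e^F$ over $K$ replicas. The law of $F$ is the same at every configuration, so $\E\langle(Z_K-\langle e^F\rangle)^2\rangle\le C/K$. The logarithms of $Z_K$ and $\langle e^F\rangle$ are bounded in $L^2$, by Jensen's inequality from below and by $\log x\le x$ from above. Hence $\E\langle\log Z_K\rangle$ approximates $\E\log\langle e^F\rangle$ as $K\to\infty$, uniformly over Gibbs measures. After integrating out the $\bg_i$, the former is the mean of a bounded continuous function of finitely many overlaps.

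By Fact \ref{f:sync}, the off-diagonal limit array $(Q_{\ell\ell'})$ is also the limit of the cascade arrays associated with $p^K$. Now let $q$ be any step path, let $w(\alpha)$ be a Gaussian field on its cascade with covariance $q_{\alpha\wedge\alpha'}$, and include an independent $G$ in the Gibbs average. The replicas of $w(\alpha)+(I-q_N)^{1/2}G$ have covariance $q_{\alpha\wedge\alpha'}$ off the diagonal and $I$ on it. Fact \ref{f:rpc} gives
\begin{equation}\label{Vrpc}
\E\log\sum_\alpha v_\alpha\E_G\exp f\big(w(\alpha)+(I-q_N)^{1/2}G\big)=V_f(q).
\end{equation}
The recursion is additive over independent copies, so $J$ copies give $JV_f(q)$. Taking $q=p^K$ proves (b).
\end{proof}

\noindent{\bf Step 2: Upper bound.}
Fix $\eta>0$ and a step path $q$ with $N\ge1$ and $q_N\prec I$. Build the enriched model on its break points, and consider
\[
\Theta_n(\lambda,h,y)=\Phi_n(\lambda,h,y)-\pi_n(y)-n\Big[\lambda\big(V_\phi(q)+\eta\big)+S(q)-\frac12\int_0^1h\cdot q\Big].
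\]
We claim that $\limsup n^{-1}\sup\Theta_n\le0$. Suppose instead that $\sup\Theta_n\ge cn$ along a subsequence.

Apply Lemma \ref{l:init} to $q+\kappa I$, with $\kappa>0$ so small that $q_N+\kappa I\prec I$. With \eqref{der} and \eqref{inc}, it gives $\Theta_n\le Cn-c'n\tr h_N$ for large $n$. So the supremum is attained at a point $(\lambda_n,h_n,y_n)$ with $h_n$ bounded. Lemma \ref{l:init} applied to $q$ gives $\Theta_n(0,h_n,y_n)\le o(n)$, so $\lambda_n>0$. The left derivative in $\lambda$ is therefore nonnegative, which means
\begin{equation}\label{contact}
\E\log\langle e^{\phi(\X^\tp\bg)}\rangle\ge V_\phi(q)+\eta .
\end{equation}

Let $p$ be given by Proposition \ref{p:over}. For $P\succeq0$, the derivative of $\Theta_n$ in the direction $\dot h_i=P\mathbf1\{i\ge j\}$ is nonpositive. By \eqref{der} and part (a),
\[
\int_u^1P\cdot p\ge\int_u^1P\cdot q\qquad\text{for }u\in\{\zeta_0,\dots,\zeta_N,1\}.
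\]
The left side is concave in $u$, and the right side is affine between these points. So the inequality holds for all $u$, and $\int_u^1(p^K-q)\succeq-I/K$. By Lemma \ref{l:mono} and part (b), the left side of \eqref{contact} has limit at most $V_\phi(q)$. This contradiction proves the claim.

Evaluate $\Theta_n$ at $(\delta,0,\pmb1)$, use \eqref{depois}, and let $\eta\to0$. We obtain
\[
\limsup\frac1n\E\log\int e^{m\widehat\phi}d\X\le\cP(\phi).
\]

\noindent{\bf Step 3: Cutting by a random hyperplane.}
Take $h=0$, any fixed cascade, and $\lambda'=\delta(n-1)/n$. The models at $(n,\lambda')$ and $(n-1,\delta)$ have the same mean number of rows. We show that for fixed $\eps>0$, uniformly in $y$,
\begin{equation}\label{cut}
\Phi_n(\lambda',0,y)-\Phi_{n-1}(\delta,0,y)\ge\log\E e^{\psi_\eps(G)}-\E\log\langle e^{\psi_\eps(\X^\tp\bg)}\rangle-2\delta dL^2\eps-o(1),
\end{equation}
where $\langle\cdot\rangle$ belongs to the first model.

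Condition on $\bg$, and put $\pmb e=\bg/\|\bg\|_2$ and $w=\X^\tp\pmb e$. Under $d\X$,
\[
\X=\pmb ew^\tp+\X'(I-ww^\tp)^{1/2},
\]
where $\X'$ is a uniform orthonormal frame in $\pmb e^\perp$, independent of $w$. Let $Z(w)$ be the partition function in which only $\X'$ and $\alpha$ are integrated. For a given $w$, the overlaps satisfy
\[
Q_{12}=ww^\tp+(I-ww^\tp)^{1/2}Q'_{12}(I-ww^\tp)^{1/2},\qquad\|Q_{12}-Q'_{12}\|\le3|w|^2 .
\]
Since $\sigma_n^2=o(n)$ and $\sigma_n^2-\sigma_{n-1}^2\to0$, Lemma \ref{l:comp} gives
\[
\E\log Z(w)\ge\Phi_{n-1}(\delta,0,y)-\big(\tfrac32\delta L^2+o(1)\big)n|w|^2-o(1).
\]
Let $\E_w^*$ denote the law of $w$ reweighted by $\exp\psi_\eps(\|\bg\|_2w)$. By Jensen's inequality,
\[
\log\Big(Z\langle e^{\psi_\eps(\X^\tp\bg)}\rangle\Big)\ge\log\E_we^{\psi_\eps(\|\bg\|_2w)}+\E_w^*\log Z(w).
\]
Now $\sqrt n\,w$ converges in law to $G$ and $\|\bg\|_2^2/n\to1$. So the first term on the right tends to $\log\E e^{\psi_\eps(G)}$, and $n\E_w^*|w|^2\to d\eps/(1+\eps)$. These two quantities are bounded in absolute value by $d\|\bg\|_2^2/(2\eps n)$ and by $d$, so they also converge in mean. Taking expectations proves \eqref{cut}.

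\medskip\noindent{\bf Step 4: Lower bound.}
Let $\Phi_n^*=\max_y\{\Phi_n(\delta,0,y)-\pi_n(y)\}$. We have $\liminf\Phi_n^*/n\ge\liminf(\Phi_n^*-\Phi_{n-1}^*)$. Pass to a subsequence attaining the latter limit, which we may assume is not $+\infty$. Let $y$ be a maximizer for $\Phi^*_{n-1}$. Since $\pi_n-\pi_{n-1}\to0$ uniformly,
\begin{equation}\label{ass}
\Phi_n^*-\Phi_{n-1}^*\ge\big[\Phi_n(\delta,0,y)-\Phi_n(\lambda',0,y)\big]+\big[\Phi_n(\lambda',0,y)-\Phi_{n-1}(\delta,0,y)\big]-o(1).
\end{equation}
The first bracket is $O(1)$ for every value of $y$, by \eqref{inc}. The second is bounded below, by \eqref{cut} and $\psi_\eps\le0$. Hence
\[
\Phi_n(\lambda',0,y)-\pi_n(y)\ge\Phi^*_{n-1}-C\ge\Phi^*_n-C'\ge\max_{y'}\{\Phi_n(\lambda',0,y')-\pi_n(y')\}-C'' .
\]
So Proposition \ref{p:over} applies to the model at $(n,\lambda')$ and yields a path $p$.

The first bracket in \eqref{ass} equals $\E\log\langle\exp\sum_{i\le J}\phi(\X^\tp\bg_i)\rangle$, where $J$ is Poisson with mean $\delta$. By part (b) and \eqref{inc}, it tends to $\delta\lim_KV_\phi(p^K)$. For the second bracket we use \eqref{cut}, part (b) and \eqref{Spsi}. With \eqref{depois}, the result is
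\begin{equation}\label{low}
\liminf\frac1n\E\log\int e^{m\widehat\phi}d\X\ge\inf_q\Big\{\delta V_\phi(q)+S\Big(\frac q{1+\eps}\Big)\Big\}-2\delta dL^2\eps ,
\end{equation}
where the infimum is over all step paths. Lemma \ref{l:mono} gives $V_\phi(q)\ge V_\phi(q/(1+\eps))-\eps L^2/2$. So the right side of \eqref{low} is at least $\cP(\phi)-C\eps$. Letting $\eps\to0$ completes the proof. \qed

\subsection{Proof of Theorem \ref{t:E}}
\noindent{\bf Step 1: Zero temperature.}
By a covering argument, every Frobenius ball of radius $1/\beta$ in $\V_n$ has measure at least $(C\beta)^{-nd}$, for $\beta\ge2$. On \eqref{op}, the function $\widehat\phi$ is $3L$-Lipschitz. Hence
\begin{equation}\label{sand}
0\le\max_{\X}\widehat\phi(\X)-\frac1{\beta m}\log\int e^{\beta m\widehat\phi}d\X\le\frac{3L+d\log(C\beta)}\beta .
\end{equation}
By Theorem \ref{t:P}, the maximum converges in probability to $\lim_{\beta\to\infty}\cP(\beta\phi)/(\beta\delta)$, and this limit exists. We identify it with $\cE(\phi)$.

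Given a scheme and a large $\beta$, put $P=(I+\Gamma/\beta)^{-1/2}$. Consider the step path $\tilde q$ with break points $\gamma_j/\beta$ and values $Pq_jP$. Its matrices $D_j$ are those of the scheme transformed by $D\mapsto PDP/\beta$. So $2S(\tilde q)/\beta$ tends to the square bracket in \eqref{E}. Also, $V_{\beta\phi}(\tilde q)/\beta$ is obtained from the recursion \eqref{rec} of the scheme, with terminal function
\[
\frac1\beta\log\E\exp\Big[\beta\phi\big(P(\xi+(\Gamma/\beta)^{1/2}G)\big)\Big].
\]
This function tends to $f_N(\xi)$ by Laplace's method, and it is bounded by $C(1+|\xi|)$ in absolute value. Dominated convergence shows that the limit is at most $\cE(\phi)$.

Conversely, fix $c>0$ and put $\eps=c/\beta$. A step path $q$ defines a scheme with $N+1$ levels, with $\gamma_j=\beta\zeta_j$, the same $q_j$, and $\Gamma=cI$. Its terminal function is at most $\phi+cL^2/2$. Its square bracket equals $\beta^{-1}[2S(q/(1+\eps))+d\log(1+1/\eps)]$. Therefore
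\[
\cE(\phi)\le\frac1{\beta\delta}\Big\{\delta V_{\beta\phi}(q)+S\Big(\frac q{1+\eps}\Big)\Big\}+\frac{cL^2}2+\frac d{2\beta\delta}\log\Big(1+\frac\beta c\Big).
\]
Take the infimum over $q$ and apply \eqref{low} to $\beta\phi$. We get
\[
\cE(\phi)\le\frac{\cP(\beta\phi)}{\beta\delta}+\big(2d+\tfrac12\big)cL^2+\frac d{2\beta\delta}\log\Big(1+\frac\beta c\Big).
\]
Letting $\beta\to\infty$ and then $c\to0$ proves \eqref{gs}.

\medskip\noindent{\bf Step 2: The minimax identity.}
The upper bound in \eqref{mm} follows from \eqref{gs}. For the lower bound we may assume that the $\phi_j$ are bounded. Indeed, on \eqref{op}, truncating them at a large level $K$ changes every $\widehat\phi_j(\X)$ by $O(1/K)$, and by \eqref{gs} it changes the right side of \eqref{mm} by $O(1/K)$.

Fix $\beta$, and put $F(\mu)=\cP(\beta\sum_j\mu_j\phi_j)$ for $\mu\in\R^J$. By Theorem \ref{t:P}, $F$ is convex and $F(0)=0$. By \eqref{Vrpc}, the Hessian of $\mu\mapsto V_{\beta\sum\mu_j\phi_j}(q)$ is an averaged covariance matrix of bounded functions, so it is bounded uniformly in $q$. Thus $F(\mu)-C|\mu|^2$ is an infimum of concave functions, and it is concave. A convex function with this property is differentiable.

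Let $\mu^*$ minimize $F$ on the simplex. Optimality and convexity give
\[
\partial_jF(\mu^*)\ge\mu^*\cdot\nabla F(\mu^*)\ge F(\mu^*)\qquad\text{for all }j .
\]
Consider the probability measure on $\V_n$ proportional to $\exp(\beta m\sum_j\mu_j^*\widehat\phi_j)$. By Markov's inequality and Theorem \ref{t:P}, for $\eps,\eta>0$ the mass of $\{\beta(m/n)\widehat\phi_j\le\partial_jF(\mu^*)-\eps\}$ is at most
\[
\exp\Big(n\big[\eta(\partial_jF(\mu^*)-\eps)+F(\mu^*-\eta e_j)-F(\mu^*)+o(1)\big]\Big),
\]
where $o(1)$ tends to zero in probability. By differentiability, the exponent is negative for small $\eta$. So with high probability a single $\X$ satisfies $\widehat\phi_j(\X)\ge(F(\mu^*)-2\eps)/(\beta\delta)$ for all $j$. By \eqref{sand}, $F(\mu)/(\beta\delta)\to\cE(\sum\mu_j\phi_j)$ uniformly on the simplex as $\beta\to\infty$. This proves \eqref{mm}. \qed

\section{Proof of Main Results}\label{s:proof}
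\subsection{The Worst Imbalance of One Profile}
An intensity residual can place a constant share of its mass on a single row. The next lemma, proved in Appendix \ref{a:spike}, shows that truncation loses nothing even so.

\begin{lemma}\label{l:spike}
Let $r\in\mathscr R_2$ and $t\ge0$. Then $\cE(|r-t|):=\lim_{K\to\infty}\cE(|r_K-t|)$ exists, and $\max_{\X}\widehat{|r-t|}(\X)$ converges to it in probability.
\end{lemma}

\begin{proposition}\label{p:one}
For every profile $r\in\mathscr R_k$ and $s\in(0,1)$, in probability,
\[
\max_{\X\in\V_n}B_s\big(r(\A\X)\big)\longrightarrow b_s(r):=\inf_{t\ge0}\big\{\cE(|r-t|)-(1-2s)t\big\}.
\]
\end{proposition}
\begin{proof}
The upper bound follows from \eqref{B} together with \eqref{gs} or Lemma \ref{l:spike}.

For the lower bound, first let $r$ be Lipschitz. On \eqref{op} we have $\bar r\le18$, so the minimum in \eqref{B} may be restricted to $[0,18/s]$. Up to an error $2\eps$, it may be restricted to an $\eps$-net $t_1,\dots,t_J$ of that interval. Apply \eqref{mm} to $\phi_j=|r-t_j|-(1-2s)t_j$. By convexity,
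\[
\sum_j\mu_j\phi_j\ge|r-\bar t|-(1-2s)\bar t,\qquad\bar t=\sum_j\mu_jt_j .
\]
So the right side of \eqref{mm} is at least $b_s(r)$.

For $r\in\mathscr R_2$, apply this to $r_K$. Since $r\ge r_K\ge0$,
\begin{equation}\label{trunc}
|r(\xi)-t|\ge|r_K(\xi)-t|-2t\,\mathbf1\{|\xi|>K\}.
\end{equation}
With \eqref{op}, this gives $B_s(r(\A\X))\ge B_s(r_K(\A\X))-C/(sK^2)$. The functions $t\mapsto\cE(|r_K-t|)$ are $1$-Lipschitz, so they converge uniformly on $[0,18/s]$, which contains the minimizers. Thus $b_s(r_K)\to b_s(r)$.
\end{proof}

The family $\mathscr R_1$ is not compact. We reduce it to bounded $R$.
\begin{lemma}\label{l:R}
Let $\delta>2$, $s<1/2$ and $\eps>0$. There is $R_0$ such that, with high probability, for every amplitude residual $\br$ with $R\ge R_0$ there is one, $\br'$, with $R=R_0$ and $B_s(\br)\le B_s(\br')+2\eps$.
\end{lemma}
\begin{proof}
Let $r_i=\min(|\ba_i^\tp\bu|,R|\ba_i^\tp\bv|)$, and let $\mathcal T$ index $n-1$ smallest values of $|\ba_i^\tp\bv|$. By Lemma \ref{l:small}, at most $\eta m+1$ indices outside $\mathcal T$ have $|\ba_i^\tp\bv|\le\kappa$. So \eqref{op} and the Cauchy--Schwarz inequality give
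\begin{equation}\label{offT}
\frac1m\sum_{i\notin\mathcal T}\big(|\ba_i^\tp\bu|-r_i\big)\le3\sqrt{2\eta}+\frac9{R_0\kappa}\le\eps,
\end{equation}
if $\eta$ is small and then $R_0$ is large. This holds for all $\bu,\bv$ and $R\ge R_0$.

Let $\vartheta$ be a maximizer in \eqref{B} with at most $\lceil sm\rceil$ nonzero entries, and put $c_i=2\vartheta_i-1$. At least $n-1$ indices have $c_i\le0$. Choose a set $\mathcal T'$ of $n-1$ such indices that contains $\{i\in\mathcal T:c_i\le0\}$. Let $\bv'$ be a unit vector orthogonal to $\ba_i$ for all $i\in\mathcal T'$, and let $\br'$ be the residual of $(\bu,\bv',R_0)$. Then $\br'$ vanishes on $\mathcal T'$, and \eqref{offT} holds for $(\br',\mathcal T')$. Therefore
\[
\sum_ic_ir_i\le\sum_{i\notin\mathcal T'}c_ir_i\le\sum_{i\notin\mathcal T'}c_i|\ba_i^\tp\bu|+\eps m\le\sum_ic_ir_i'+2\eps m .
\]
In the middle step, the terms with $c_i>0$ use $r_i\le|\ba_i^\tp\bu|$. The other terms have $i\notin\mathcal T$ and use \eqref{offT}.
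\end{proof}

\subsection{Recovery and Failure in the Three Models}
\begin{proof}[Proof of the threshold formulas in Theorems \ref{t:amp}, \ref{t:int} and \ref{t:lin}]
Let $s^*$ be the stated value, so that
\[
1-2s^*=\sup_{r\in\mathscr R_k}\inf_{t>0}\frac{\cE(|r-t|)}t .
\]
Since $0\le\cE(|r-t|)\le t+18$, we have $s^*\in[0,1/2]$.

Suppose $s<s^*$, and put $\Delta=(s^*-s)/2$. For every profile, some $t>0$ satisfies $\cE(|r-t|)<(1-2(s+\Delta))t$. Hence $b_{s+\Delta}(r)\le0$. On \eqref{op}, the quantity $B_{s+\Delta}(r(\A\X))$ is Lipschitz in the parameters $(\theta,R)$ of $r$ for $R\le R_0$, uniformly in $\X$ and $n$. Apply Proposition \ref{p:one} on a finite net of parameters, and use Lemma \ref{l:R} when $k=1$. It follows that, with high probability, all residuals satisfy $B_{s+\Delta}(\br)\le c_0\Delta/2$. By \eqref{slope} and Lemma \ref{l:small}, they satisfy $B_s(\br)\le-c_0\Delta/2$. Lemma \ref{l:rob} gives part (i) of Definition \ref{d:sharp}, with $C=8/c_0$.

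Suppose $s>s^*$, and put $\Delta=(s-s^*)/3$. Some profile satisfies $\cE(|r-t|)\ge(1-2(s^*+\Delta))t$ for all $t\ge0$, so $b_{s^*+\Delta}(r)\ge0$. By Proposition \ref{p:one}, with high probability some residual has $B_{s^*+\Delta}(\br)\ge-c_0\Delta/2$. By \eqref{slope} it has $B_{s^*+2\Delta}(\br)>0$. Since $\lceil(s^*+2\Delta)m\rceil\le sm$ for large $m$, Lemma \ref{l:rob} gives part (ii).
\end{proof}

\begin{proof}[Proof of the remaining assertions]
\emph{Amplitude.} Since $r_i\le|\ba_i^\tp\bu|$, the Cauchy--Schwarz inequality and \eqref{op} give $B_s(\br)\le6\sqrt s-c_0$ for all residuals. This is negative for small $s$, so $s^{*,1}(\delta)>0$.

\emph{Intensity.} Let $\pmb e=\ba_1/\|\ba_1\|_2$, and let $\A'$ consist of the other rows. The vector $\bg=\A'\pmb e$ is standard Gaussian. It is independent of $\A'(\pmb e^\perp)$, which is a uniformly distributed subspace of dimension $n-1$. Write $\bg=\bg^\parallel+\bg^\perp$ with respect to this subspace. Choose $\x\in\pmb e+\pmb e^\perp$ and $\y\in\pmb e^\perp$ such that
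\[
\A'\x=\bg^\perp,\qquad\A'\y=\frac{\|\bg^\perp\|_2}{\sqrt5\,\|\bg^\parallel\|_2}\,\bg^\parallel .
\]
The directions of $\bg^\perp$ and $\bg^\parallel$ form a uniformly distributed orthonormal pair, and $\|\bg^\perp\|_2^2/(m-n)\to1$ in probability. The first entry of $|\cA_2(\x)-\cA_2(\y)|$ is $\|\ba_1\|_2^2=(1+o(1))n$. The other entries sum to $(1+o(1))(m-n)\,\E|G_1^2-G_2^2/5|$, and
\[
\E\Big|G_1^2-\frac{G_2^2}5\Big|=\frac{12}{5\pi}\Big(\frac{\sqrt5}3+\frac23\arcsin\frac23\Big)<0.942 .
\]
Since $1.06\cdot0.942<1$, the first entry exceeds the sum of the others when $\delta\le2.06$. By Lemma \ref{l:rob}, one outlier causes failure.

\emph{Basis pursuit.} The kernel of $\pmb B$ has the same law as the range of $\A$ with $n=m-p$. All $sm$-sparse vectors are recovered if and only if $\|\pmb e_{\mathcal S}\|_1<\|\pmb e_{\mathcal S^c}\|_1$ for all nonzero $\pmb e$ in the kernel and all $|\mathcal S|\le sm$. We showed above that this holds for $s<s^{*,0}(\delta)$ and fails for $s>s^{*,0}(\delta)$, with high probability.
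\end{proof}

\appendix
\section*{Appendix}
\section{Cascades and Synchronization}\label{a:facts}
\begin{fact}[{\cite[Section 2.3 and Theorem 4.4]{Pan}}]\label{f:rpc}
For $0<\zeta_1<\dots<\zeta_N<1$, the Ruelle cascade $(v_\alpha)_{\alpha\in\mathbb N^N}$ is a random probability measure on the leaves of a rooted tree of depth $N$. Let $\alpha\wedge\alpha'\in\{0,\dots,N\}$ be the depth of the last common ancestor of two leaves. Attach independent random variables to the non-root vertices, identically distributed at each depth and independent of the cascade. Let $Y_\alpha$ be a fixed function $Y_N$ of the variables on the path to $\alpha$, with $\E e^{Y_\alpha}<\infty$. Put $Y_{j-1}=\zeta_j^{-1}\log\E_je^{\zeta_jY_j}$, where $\E_j$ integrates the variable at depth $j$. Then:
\begin{itemize}
\item[(a)] $\log\sum_\alpha v_\alpha e^{Y_\alpha}$ has mean $Y_0$, and its mean absolute deviation is bounded in terms of $\zeta$ only;
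\item[(b)] two leaves sampled with weights proportional to $v_\alpha e^{Y_\alpha}$ satisfy $\alpha\wedge\alpha'\ge j$ with averaged probability $1-\zeta_j$.
\end{itemize}
\end{fact}
The deviation bound in (a) follows from the usual proof of the formula for the mean. For the unnormalized weights $w_\alpha$, the sum $\sum w_\alpha e^{Y_\alpha}$ has the law of $e^{Y_0}\sum w_\alpha$, and $\E|\log\sum w_\alpha|<\infty$.

\begin{fact}[{\cite{Pan2} and \cite[Section 2.4]{Pan}}]\label{f:sync}
Let $(Q_{\ell\ell'})_{\ell,\ell'\ge1}$ be a bounded random array of square matrices with a deterministic constant diagonal. Assume that it is positive semidefinite as a block matrix and that its law is invariant under finite permutations of the indices. Consider the countable family of kernels
\[
C(Q)=\prod_{i=1}^Jv_i^\tp Q^{\circ a}v_i,\qquad J,a\ge1,\quad v_i\text{ rational vectors},
\]
where $Q^{\circ a}$ is the entrywise power. Suppose that the Ghirlanda--Guerra identities
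\begin{equation}\label{gg}
\E[F\,C(Q_{1,K+1})]=\frac1K\E[F]\,\E[C(Q_{12})]+\frac1K\sum_{\ell=2}^K\E[F\,C(Q_{1\ell})]
\end{equation}
hold for all these kernels, all $K\ge2$ and all bounded continuous functions $F$ of $(Q_{\ell\ell'})_{\ell,\ell'\le K}$. Put $T_{\ell\ell'}=\tr Q_{\ell\ell'}$. Then:
\begin{itemize}
\item[(a)] $Q_{\ell\ell'}=\Psi(T_{\ell\ell'})$ almost surely for $\ell\ne\ell'$, where $\Psi$ is a deterministic, Lipschitz, nondecreasing map into the symmetric positive semidefinite matrices;
\item[(b)] the law of $(T_{\ell\ell'})_{\ell\ne\ell'}$ is determined by that of $T_{12}$. If nonnegative nondecreasing step functions with values $\chi_j$ on $[\zeta_j,\zeta_{j+1})$ converge in $L^1$ to the quantile function of $T_{12}$, then the arrays $(\chi_{\alpha^\ell\wedge\alpha^{\ell'}})_{\ell\ne\ell'}$, sampled from the corresponding cascades, converge in law to $(T_{\ell\ell'})_{\ell\ne\ell'}$.
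\end{itemize}
\end{fact}

\section{Gaussian Computations}\label{a:gauss}
In the first two proofs we may assume that $\phi$ is smooth with bounded derivatives. Mollification approximates $\phi$ uniformly and does not increase $L$.

\subsection{Proof of Lemma \ref{l:mono}}
Use common break points for $p$ and $q$. We first compute the derivative of $V_\phi$ at an arbitrary step path $q$. Define a Markov chain by $\xi^0=q_0^{1/2}G$ and, for $1\le j\le N+1$, by giving $\xi^j$ the law $\mathcal N(\xi^{j-1},q_j-q_{j-1})$ reweighted by $\exp[\zeta_j(f_j(\xi^j)-f_{j-1}(\xi^{j-1}))]$. Put
\[
K_j=\E\big[\nabla f_j\nabla f_j^\tp(\xi^j)\big],\qquad M_j=\E\big[\nabla^2f_j(\xi^j)\big]+\zeta_jK_j .
\]
Differentiating \eqref{rec} once shows that $\nabla f_j(\xi^j)$ is a martingale. Hence $0\preceq K_0\preceq\dots\preceq K_N$ and $\tr K_N\le L^2$. Differentiating twice shows that
\[
M_{j+1}=\E\big[\nabla^2f_j(\xi^j)\big]+\zeta_{j+1}K_j=M_j+(\zeta_{j+1}-\zeta_j)K_j .
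\]
By the heat equation, the derivative of $V_\phi$ with respect to the increment $q_j-q_{j-1}$ is $M_j/2$, where $q_{-1}=0$. So its derivative with respect to $q_j$ is $-\frac12(\zeta_{j+1}-\zeta_j)K_j$.

At each point of the segment from $q$ to $p$, summation by parts with $K_{-1}=0$ now gives the derivative
\[
-\frac12\sum_{j=0}^N(K_j-K_{j-1})\cdot\int_{\zeta_j}^1(p-q)\le\frac\eps2\tr K_N\le\frac{\eps L^2}2 .
\]
Integrating along the segment proves the lemma. \qed

\subsection{Proof of Lemma \ref{l:comp}}
Interpolate between independent copies of the two systems with weights $\sqrt{1-\tau}$ and $\sqrt\tau$. Let $o^1,o^2$ be replicas from the interpolating Gibbs measure. Since $Q'-Q$ vanishes on the diagonal, Gaussian integration by parts gives the derivative
\begin{multline*}
-\frac12\sum_{i\le M}\E\Big\langle\nabla\phi(Y_i(o^1))^\tp(Q'-Q)(o^1,o^2)\nabla\phi(Y_i(o^2))\Big\rangle\\
+\frac12\E\big\langle(c'-c)(o^1,o^1)-(c'-c)(o^1,o^2)\big\rangle .
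\end{multline*}
Its absolute value is at most the stated bound. \qed

\subsection{Proof of Lemma \ref{l:init}}
Let $\Xi(W)=\int e^{\sqrt n\,W\cdot\X}d\X$. This function is convex and invariant under $W\mapsto WO$ for orthogonal $O$. If $P\succeq I$, then $P^{-1}$ is a convex combination of orthogonal matrices, so $\Xi(W)\le\Xi(WP)$.

Write a standard Gaussian $n\times d$ matrix as $\pmb Y=\sqrt n\,\X P$, where $P=(\pmb Y^\tp\pmb Y/n)^{1/2}$ is independent of the uniform frame $\X$. By the central limit theorem, the event $I\preceq P^2\preceq(1+n^{-1/2})I$ has probability bounded below. For $\Lambda\succ0$,
\[
\E\exp\Big(W\cdot\pmb Y-\tfrac12(\Lambda-I)\cdot\pmb Y^\tp\pmb Y\Big)=(\det\Lambda)^{-n/2}\exp\Big(\tfrac12\tr W\Lambda^{-1}W^\tp\Big).
\]
Restricting the expectation to that event gives
\[
\log\Xi(W)\le\tfrac12\tr W\Lambda^{-1}W^\tp+\tfrac n2\big(\tr\Lambda-d-\log\det\Lambda\big)+C\sqrt n\,(1+\|\Lambda\|).
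\]

Put $\Lambda_0=D_0^{-1}$ and $\Lambda_j=\Lambda_{j-1}+\zeta_j(h_j-h_{j-1})$, and take $\Lambda=\Lambda_N$. By Fact \ref{f:rpc}, $\Phi_n(0,h,0)$ is computed by a recursion that is monotone in its terminal function. Insert the last bound and apply \eqref{quad} to each row, with $\zeta=-\zeta_j$. Up to the stated error, $2\Phi_n(0,h,0)/n$ is at most
\[
\Upsilon=h_0\cdot D_0+\sum_{j=1}^N\frac1{\zeta_j}\log\frac{\det\Lambda_j}{\det\Lambda_{j-1}}-\log\det\Lambda_N+\tr(\Lambda_N-h_N)-d .
\]

Let $c_j=1/\zeta_j-1/\zeta_{j+1}>0$, so that $\sum_{j=1}^Nc_j=1/\zeta_1-1$. The definition of $D_j$ gives $I-\int_{\zeta_j}^1q=D_j+\zeta_jq_j$. Therefore
\[
\tr h_N-\int_0^1h\cdot q=h_0\cdot D_0+\sum_{j=1}^N(\Lambda_j-\Lambda_{j-1})\cdot E_j,\qquad E_j=q_j+D_j/\zeta_j .
\]
With $E_{N+1}=I$, we have $E_j-E_{j+1}=c_jD_j$ and $E_1=q_0+D_0/\zeta_1$. Summation by parts yields
\[
\tr(\Lambda_N-h_N)+\int_0^1h\cdot q=-h_0\cdot D_0+q_0\cdot D_0^{-1}+\frac d{\zeta_1}-\sum_{j=1}^Nc_j\,\Lambda_j\cdot D_j .
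\]
The logarithmic terms of $\Upsilon$ sum to $\zeta_1^{-1}\log\det D_0+\sum_jc_j\log\det\Lambda_j$. Those of $2S(q)$ sum to $\zeta_1^{-1}\log\det D_0-\sum_jc_j\log\det D_j$. Hence
\[
\Upsilon+\int_0^1h\cdot q-2S(q)=\sum_{j=1}^Nc_j\big[\log\det(\Lambda_jD_j)-\tr(\Lambda_jD_j)+d\big]\le0,
\]
because $\Lambda_jD_j$ has positive eigenvalues and $\log x\le x-1$. \qed

\section{Proof of Lemma \ref{l:spike}}\label{a:spike}
Write $r(\xi)=|\xi^\tp P\xi|$ with $P$ symmetric and $\|P\|\le1$. Put
\[
F(\A)=\max_{\X}\widehat{|r-t|}(\X),\qquad F_K(\A)=\max_{\X}\widehat{|r_K-t|}(\X).
\]
We show that there are numbers $\eta_K\to0$ such that, for each large $K$,
\begin{equation}\label{spk}
|F(\A)-\cE(|r_K-t|)|\le\eta_K\qquad\text{with high probability}.
\end{equation}
This implies that $\cE(|r_K-t|)$ is Cauchy in $K$ and that $F(\A)$ converges to its limit. The lower bound on $F(\A)$ follows from \eqref{trunc}, \eqref{op} and \eqref{gs}. For the upper bound we rotate the longest rows so that they become short.

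Assume \eqref{op}. Put $\eps=18/K^2$ and $J=2\lceil\eps m\rceil$. Let $\mathscr O$ be the set of products of at most two reflections of $\R^m$ with $J$-sparse normal vectors. Given $\X$, let $\mathcal I$ index the $J$ longest rows of $\pmb Z=\A\X$. All other rows have length at most $K$. Let $\pmb Z_{\mathcal I}$ be $\pmb Z$ with these other rows set to zero. There are orthonormal vectors $\pmb e_1,\pmb e_2$ supported on $\mathcal I$, whose span contains the columns of $\pmb Z_{\mathcal I}$, such that
\[
\pmb Z_{\mathcal I}P\pmb Z_{\mathcal I}^\tp=\mu_1\pmb e_1\pmb e_1^\tp+\mu_2\pmb e_2\pmb e_2^\tp .
\]
The values of $r$ on the rows in $\mathcal I$ are the absolute diagonal entries of this matrix, so they sum to at most $|\mu_1|+|\mu_2|$.

Split $\mathcal I$ into two equal halves, with normalized indicator vectors $\pmb f_1,\pmb f_2$. Some $O\in\mathscr O$ acts only on the coordinates in $\mathcal I$ and sends $\pmb e_1,\pmb e_2$ to $\pmb f_1,\pmb f_2$. The rows of $O\pmb Z$ in $\mathcal I$ have squared length at most $2\|\pmb Z\|_F^2/J\le K^2$. Since $\pmb f_1$ and $\pmb f_2$ have disjoint supports, the values of $r$ on these rows sum to exactly $|\mu_1|+|\mu_2|$. Thus $r=r_K$ on all rows of $O\pmb Z$, and
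\begin{equation}\label{rot}
F(\A)\le\sup_{O\in\mathscr O}F_K(O\A)+2tJ/m .
\end{equation}

We have $|r_K(\xi)-r_K(\xi')|\le(|\xi|+|\xi'|)|\xi-\xi'|$. So on the set $\{\|\A\|\le3\sqrt m\}$, which is invariant under $\A\mapsto O\A$,
\[
|F_K(\A)-F_K(\A')|\le C\|\A-\A'\|/\sqrt m,
\]
with $C$ independent of $K$. Extend $F_K$ from this set to a function on all matrices that is $C/\sqrt m$-Lipschitz in the Frobenius norm. By \eqref{gs}, the median of the extension tends to $\cE(|r_K-t|)$. For fixed $O$, the matrix $O\A$ has the law of $\A$. By Gaussian concentration, the extension evaluated at $O\A$ exceeds its median by $\eta$ with probability at most $e^{-c\eta^2m}$.

For small $\eps$, the set $\mathscr O$ has an $\eps$-net in operator norm of size $\exp(C\eps\log(1/\eps)\,m)$. A union bound gives, with high probability,
\[
\sup_{O\in\mathscr O}F_K(O\A)\le\cE(|r_K-t|)+C\sqrt{\eps\log(1/\eps)} .
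\]
Together with \eqref{rot}, this proves \eqref{spk}. \qed

\end{document}
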